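\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\DeclareMathOperator{\mosc}{mosc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[A Stein theorem for the Monge--Amp\`ere equation]{A Stein theorem and Hessian potential estimates for the Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strictly convex solutions of $\det D^2u=f$, with $f$ between two positive constants, are of class $C^2$ when $Df$ lies in the Lorentz space $L(n,1)$ or, more generally, when $f$ has Dini mean oscillation. A pure second derivative $u_{ee}$ is controlled by the square of the $L(n,1)$ norm of $f_e$ alone, and $\log|D^2u|$ is controlled pointwise by a Wolff potential of $|Df|^{n-1}$. The Lorentz exponent, the square, the logarithm and the power $n-1$ are optimal.
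\end{abstract}

\maketitle

\section{Introduction}

This paper determines the borderline Sobolev regularity of the density under which solutions of the Monge--Amp\`ere equation have continuous second derivatives. The linear model comes from a theorem of Stein \cite{St}: a function on $\R^n$, $n\geq2$, is continuous when its gradient belongs to the Lorentz space $L(n,1)$, whose norm is
\[
\|g\|_{L(n,1)}:=\int_0^\infty|\{|g|>t\}|^{1/n}\,dt .
\]
For the equation $\Delta u=f$, Calder\'on--Zygmund theory turns this into the implication
\begin{equation}\label{stein}
Df\in L(n,1)\quad\Longrightarrow\quad D^2u\ \text{is continuous}.
\end{equation}
The corresponding criterion for the continuity of $Du$ has nonlinear versions, for instance for the $p$-Laplace system \cite{KM} and for uniformly elliptic fully nonlinear equations \cite{DKM}. We ask whether \eqref{stein} is true for strictly convex Alexandrov solutions of
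\begin{equation}\label{MA}
\det D^2u=f\quad\text{in }\Omega,\qquad 0<\lambda\leq f\leq\Lambda ,
\end{equation}
where $\Omega\subset\R^n$ is bounded, open and convex.

Pogorelov's interior estimate \cite{Po} uses two derivatives of $f$. Caffarelli \cite{C2} proved that $u\in C^{2,\alpha}$ if $f\in C^{0,\alpha}$, and that $u\in W^{2,p}$ for all $p<\infty$ if $f$ is continuous. Continuity of $f$ does not make $D^2u$ bounded \cite{Wa}. Dini continuity gives $u\in C^2$; see Jian and Wang \cite{JW}, and \cite{FJM,CO} for the nonlinear dependence of the estimates on $f$. Huang \cite{Hu} estimated $D^2u$ in terms of the mean oscillation of $f$ over the sections of $u$, which depend on the solution. To our knowledge, Dini continuity is the weakest assumption on $f$ alone that was known to give $u\in C^2$ in every dimension. It does not cover \eqref{stein}. Indeed, a sum of disjoint bumps with summable heights has gradient in $L(n,1)$ whatever their radii, so its modulus of continuity can decay arbitrarily slowly.

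Write $\mosc(g,E):=\fint_E|g-(g)_E|$, where $(g)_E$ is the average of $g$ on $E$. As in the linear theory of Dong and Kim \cite{DK}, we say that $g$ has \emph{Dini mean oscillation} in an open set if, for each compact subset $K$,
\begin{equation}\label{DMO}
\int_0\varpi(r)\,\frac{dr}r<\infty,\qquad\text{where }\ \varpi(r):=\sup_{y\in K}\mosc(g,B_r(y)).
\end{equation}
This holds if $g$ is Dini continuous, and also if $Dg\in L(n,1)$ locally.

\begin{Theorem}\label{T1}
Let $u$ be a strictly convex solution of \eqref{MA}. If $Df\in L(n,1)$ locally in $\Omega$ or, more generally, if $f$ has Dini mean oscillation in $\Omega$, then $u\in C^2(\Omega)$.
\end{Theorem}

For the quantitative statements, we call a convex solution of \eqref{MA} \emph{normalised} if $B_1\subset\Omega\subset B_n$, $u\in C(\overline\Omega)$ and $u=0$ on $\partial\Omega$. Such solutions are strictly convex \cite{C1}. The next result is a Pogorelov estimate which involves a single derivative of $f$. In the other directions $f$ is only measurable.

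\begin{Theorem}\label{T2}
Let $u$ be a normalised solution and $e$ a unit vector. If the distributional derivative $f_e$ belongs to $L(n,1)(B_1)$, then
\begin{equation}\label{pog}
\|u_{ee}\|_{L^\infty(B_{1/2})}\leq c\,\big(1+\|f_e\|_{L(n,1)(B_1)}\big)^2,\qquad c=c(n,\lambda,\Lambda).
\end{equation}
\end{Theorem}

There is also a pointwise estimate. For $q\geq1$ put
\[
\W_q(x,r):=\int_0^r\Big(\fint_{B_\rho(x)}|Df|^q\Big)^{1/q}d\rho .
\]
Up to constants, $\W_1$ is the truncated Riesz potential of $|Df|$ of order one, and $\W_{n-1}$ is the Wolff potential of $|Df|^{n-1}$ with indices $(1-1/n,n)$. For the Poisson equation, $|D^2u|$ is controlled linearly by $\W_1$. For \eqref{MA} the estimate has a different form.

\begin{Theorem}\label{T3}
Let $u$ be a normalised solution with $f\in W^{1,n-1}(B_1)$. If $x\in B_{1/2}$ and $\W_{n-1}(x,1/4)<\infty$, then $u$ has a second order Taylor expansion at $x$, and
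\begin{equation}\label{wolff}
|D^2u(x)|\leq c\exp\big(c\,\W_{n-1}(x,1/4)\big),\qquad c=c(n,\lambda,\Lambda).
\end{equation}
If $\W_{n-1}(\cdot,r)\to0$ uniformly in $B_{1/2}$ as $r\to0$, then $u\in C^2(B_{1/2})$.
\end{Theorem}

In optimal transport the right-hand side is $g_0(x)/g_1(Du(x))$. The map $Du$ is not known in advance to be Lipschitz, so condition \eqref{DMO} for $g_1$ does not pass directly to $g_1(Du)$. The proof of Theorem \ref{T1} nevertheless covers this case.

\begin{Theorem}\label{T4}
Let $g_0,g_1$ be probability densities on bounded open convex sets $X,Y\subset\R^n$, both lying between positive constants. Assume that they have Dini mean oscillation, for instance that their gradients are locally in $L(n,1)$. Then the optimal map from $g_0$ to $g_1$ for the quadratic cost is a $C^1$ diffeomorphism of $X$ onto $Y$.
\end{Theorem}

These results are sharp in the following sense.

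\begin{Theorem}\label{T5}
Let $n\geq2$, $\Omega=B_1$, $\lambda=1/2$ and $\Lambda=2$.
\begin{itemize}
\item[(a)] There is a normalised solution which is not $C^{1,1}$ near the origin, although $f$ is continuous and $Df\in L(n,\gamma)$ for every $\gamma>1$.
\item[(b)] There are $\delta>0$ and smooth normalised solutions $u_T$, $T\geq2$, with densities $f_T$, such that
\[
\partial_{11}u_T(0)=e^{2\delta T},\qquad\|Df_T\|_{L(n,1)}\leq c(n)e^{\delta T},\qquad\W_{n-1}(0,1/4)\leq c(n)T,
\]
and $\W_q(0,1/4)\leq c(n,q)$ whenever $1\leq q<n-1$.
\end{itemize}
\end{Theorem}

Thus the square in \eqref{pog} and the exponential in \eqref{wolff} are needed. Moreover, no locally bounded function of $\W_q(x,1/4)$ with $q<n-1$ controls $|D^2u(x)|$. In particular, the Riesz potential controls the Hessian if and only if $n=2$.

We end with some comments on the proofs. Comparing with constant densities on shrinking sections is the method of \cite{C2,JW,Hu}. Summing inhomogeneous excess inequalities, and obtaining continuity from the uniform convergence of averages, is the scheme used for gradients in \cite{KM,BKM}. The difficulty here is that our hypotheses concern balls, while the equation sees sections of unknown eccentricity. Under \eqref{DMO}, passing from balls to sections costs only the logarithm of the eccentricity. This is the quantity that the iteration controls, so the loss can be absorbed.

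Theorem \ref{T2} is not perturbative. For $n\geq3$ we integrate a differential inequality for $\sqrt{u_{ee}}$ against Green potentials of the linearised operator. Removing one derivative from the density by integration by parts goes back, for the complex equation with $W^{1,p}$ data and $p$ above the real dimension, to Chen and He \cite{CH}. See \cite{CZ} for an integral approach to Pogorelov's estimate. The linear tools are variants of results in \cite{CG,Le}, and we prove them in the form needed. Potential estimates for the linearised equation can be found in \cite{CWZ,GL,Cu}. For $n=2$ we use the partial Legendre transform, as in \cite{Li}. The examples are variants of those of Wang \cite{Wa}; see also \cite{FJM}.

\section{Preliminary material}

\subsection{Notation}
A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$. Unless otherwise stated, $c\geq1$ is a universal constant which may change at each occurrence, and $a\approx b$ means $a/c\leq b\leq ca$. Matrices carry the operator norm, and symmetric matrices are ordered as quadratic forms. We often use that $\mosc(g,E)\leq2\fint_E|g-a|$ for every $a\in\R$.

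\subsection{Lorentz spaces and mean oscillation}
Let $g^*$ be the decreasing rearrangement of $|g|$. Then $g\in L(n,\gamma)$ means that $s^{1/n}g^*(s)\in L^\gamma(ds/s)$, and $\int_0^\infty s^{1/n}g^*\,ds/s=n\|g\|_{L(n,1)}$. For concentric balls the next lemma is \cite[Lemma 1]{KM}.

\begin{Lemma}\label{lorentz}
Let $1\leq q<n$ and $0<\sigma<1$. If the sets $F_j$ satisfy $|F_j|\approx\sigma^j|F_0|$, then
\[
\sum_{j\geq0}|F_j|^{1/n}\Big(\fint_{F_j}|g|^q\Big)^{1/q}\leq c\,\|g\|_{L(n,1)},
\]
where $c$ depends also on $q$ and $\sigma$.
\end{Lemma}

\begin{proof}
Since $g^*$ is nonincreasing, $\|g\|_{L^q(F_j)}\leq\int_0^{|F_j|}s^{1/q}g^*\,ds/s$. Multiply by $|F_j|^{1/n-1/q}$, sum, and use $\sum_{|F_j|\geq s}|F_j|^{1/n-1/q}\leq cs^{1/n-1/q}$.
\end{proof}

The function in \eqref{DMO} satisfies $\varpi(r)\leq c\varpi(s)$ for $r\leq s\leq2r$. By Poincar\'e's inequality and Lemma \ref{lorentz}, applied with $q=1$ to balls of radii $2^{-j}r_0$ with arbitrary centres in $K$, the condition $Dg\in L(n,1)$ gives $\sum_j\varpi(2^{-j}r_0)<\infty$. Hence it implies \eqref{DMO}.

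\begin{Lemma}\label{ellipsoid}
Let $g$ be locally integrable in an open set $O$, let $K\subset O$ be compact, and define $\varpi$ by \eqref{DMO}. Let $\cE\subset K$ be an ellipsoid with smallest semi-axis $l$ and largest semi-axis $d$, where $6d<\dist(K,\partial O)$. Then
\[
\mosc(g,\cE)\leq c\int_l^{6d}\varpi(r)\,\frac{dr}r .
\]
\end{Lemma}

\begin{proof}
Let $x$ be the centre of $\cE$, and let $\{y_i\}$ be a maximal $l$-separated subset of $\cE$. The balls $B_l(y_i)$ cover $\cE$. There are at most $c|\cE|/l^n$ of them, because the balls $B_{l/2}(y_i)$ are disjoint and lie in $x+2(\cE-x)$. Choose $k$ with $d\leq2^kl<2d$. Comparing averages along the chain $B_l(y_i)\subset B_{2l}(y_i)\subset\dots\subset B_{2^kl}(y_i)\subset B_{3d}(x)$ gives
\[
\fint_{B_l(y_i)}|g-(g)_{B_{3d}(x)}|\leq c\sum_{j=0}^k\varpi(2^jl)+c\varpi(3d)\leq c\int_l^{6d}\varpi(r)\,\frac{dr}r .
\]
Now sum over $i$.
\end{proof}

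\subsection{Sections}
A strictly convex solution of \eqref{MA} is of class $C^1$. We write
\[
\ell_x(y):=u(x)+Du(x)\cdot(y-x),\qquad S(x,h):=\{y\in\Omega:u(y)<\ell_x(y)+h\}.
\]
We use the following standard facts; see \cite{C1,C3,GH} and the books \cite{Gu,Fi}. In (S1)--(S3) it is assumed that $S(x,2h)\Subset\Omega$, and the constants $c_0\geq1$, $\beta>0$, $p\geq1$ are universal.

\begin{itemize}
\item[(S1)] There is a matrix $A=A(x,h)$ with $\det A=1$ such that
\begin{gather*}
x+\sqrt h\,AB_{1/c_0}\subset S(x,h)\subset\cE(x,h):=x+\sqrt h\,AB_{c_0},\\
Du(S(x,h))\subset\cE^*(x,h):=Du(x)+\sqrt h\,A^{-T}B_{c_0}.
\end{gather*}
In particular $|S(x,h)|\approx h^{n/2}$.
\item[(S2)] For $0<t\leq1$,
\[
|A(x,h)^{-1}A(x,th)|+|A(x,th)^{-1}A(x,h)|\leq ct^{\beta-1/2}.
\]
This restates the $C^{1,\alpha}$ estimate and the quantitative strict convexity of $u$.
\item[(S3)] Let $0<r<s\leq1$ and $0<\tau\leq(s-r)^ph/c$. If $y\in S(x,rh)$, then $S(y,2\tau)\subset S(x,sh)$. If $y\in S(x,h)\setminus S(x,sh)$, then $S(y,\tau)\cap S(x,rh)=\emptyset$.
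\item[(S4)] As $h\to0$, $\diam S(x,h)\to0$ locally uniformly in $x$. For normalised solutions and $x\in B_{3/4}$ the rate is universal, and $|Du(x)|\leq c$.
\item[(S5)] On a bounded convex domain, \eqref{MA} has a unique convex solution with given affine boundary values. It is strictly convex, and it is smooth in the interior if $f$ is smooth. If densities with values in $[\lambda,\Lambda]$ converge in $L^1$, the solutions converge uniformly and in $C^1_{\rm loc}$. If the density and the boundary values are constant, and the domain lies between $B_{1/c_0}$ and $B_{c_0}$, then on $B_{1/(2c_0)}$ the solution $v$ satisfies $D^2v\approx I$ and $|D^kv|\leq c(k,n,\lambda,\Lambda)$ for all $k\geq1$.
\end{itemize}

The \emph{rescaled solution} is $\tilde u(y):=h^{-1}(u-\ell_x)(x+\sqrt hAy)$. Its Hessian is $A^TD^2u\,A$, and its density is $f(x+\sqrt hAy)$. Since $\det A=1$, we have
\begin{equation}\label{norms}
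1\leq|A|\leq|A^{-1}|^{n-1},\qquad1\leq|A^{-1}|\leq|A|^{n-1},\qquad|A|\leq ch^{-1/2}\diam\Omega .
\end{equation}
Let $d(x,h):=c_0\sqrt h|A|$ and $d^*(x,h):=c_0\sqrt h|A^{-1}|$ be the largest semi-axes of $\cE(x,h)$ and $\cE^*(x,h)$. By (S2),
\begin{equation}\label{diam}
d(x,th)\leq ct^\beta d(x,h),\qquad d^*(x,th)\leq ct^\beta d^*(x,h),\qquad0<t\leq1 .
\end{equation}

\section{Proof of Theorems \ref{T1}--\ref{T4}: beginning}\label{begin}

\subsection{A linear comparison estimate}
Alexandrov's maximum principle bounds the difference of two solutions by the $n$-th root of the $L^1$ distance of their densities. To sum over scales we need the first power.

\begin{Lemma}\label{comparison}
Let $S\subset B_{c_0}$ be open and convex. Let $u,v\in C(\overline S)$ be convex solutions with densities $f,g$ taking values in $[\lambda,\Lambda]$, and with $u=v=1$ on $\partial S$. Then $\int_S|u-v|\leq c\int_S|f-g|$.
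\end{Lemma}

\begin{proof}
By (S5) we may assume that $u,v$ are smooth in $S$. The function $w:=u-v$ solves $a^{ij}w_{ij}=f-g$, where
\[
a:=\int_0^1\cof\big(tD^2u+(1-t)D^2v\big)\,dt .
\]
The matrix $a$ is symmetric and positive, and its rows are divergence free. The concavity of $\det^{1/n}$ and the arithmetic-geometric mean inequality give $\tr a\geq n\lambda^{(n-1)/n}$.

Let $\Phi\geq0$ be smooth and convex, with $\Phi=0$ near $0$ and $|\Phi'|\leq1$. Then $\Phi(w)$ has compact support in $S$, and $a^{ij}\partial_{ij}\Phi(w)\geq-|f-g|$. Multiply by $c_0^2-|y|^2$ and integrate by parts twice. This gives
\[
2\int_S\Phi(w)\tr a\leq c_0^2\int_S|f-g| .
\]
Finally let $\Phi(t)\to|t|$.
\end{proof}

\subsection{Decay of the excess}
Let $u$ be a strictly convex solution of \eqref{MA}, and let $S(x,2h)\Subset\Omega$. Define
\[
E(x,h):=\frac1h\min_P\fint_{S(x,h)}|u-P|,\qquad\omega(x,h):=\mosc(f,S(x,h)),
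\]
where $P$ runs over the polynomials of degree at most two. Both quantities are unchanged by rescaling. The choice $P=\ell_x$ shows that $E\leq1$.

\begin{Lemma}\label{decay}
There is a universal $\theta\in(0,1/4]$ such that $E(x,\theta h)\leq\frac12E(x,h)+c\,\omega(x,h)$.
\end{Lemma}

\begin{proof}
After rescaling, $x=0$, $h=1$, $\ell_0=0$ and $B_{1/c_0}\subset S:=S(0,1)\subset B_{c_0}$. Write $E=E(0,1)$, $\omega=\omega(0,1)$ and $r=1/(4c_0)$. Until $\theta$ is fixed, $c$ is independent of $\theta$. Let $v$ solve $\det D^2v=(f)_S$ in $S$, with $v=1$ on $\partial S$. Lemma \ref{comparison} gives $\int_S|u-v|\leq c\omega$.

Let $P$ attain the minimum in $E$. Since $\partial_kP$ is affine, $\partial_k(v-P)$ solves the homogeneous equation $(\cof D^2v)^{ij}\partial_{ij}w=0$. By (S5), in $B_{2r}$ this equation is uniformly elliptic, with universal bounds on each derivative of its coefficients. The interior estimates for such equations bound the $C^2$ norm of a solution by any negative Sobolev norm on a larger ball. Therefore
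\begin{equation}\label{third}
\sup_{B_r}|D^3v|\leq c\|D(v-P)\|_{W^{-n-1,2}(B_{2r})}\leq c\int_{B_{2r}}|v-P|\leq c(E+\omega).
\end{equation}

The function $u-v$ has a universal Lipschitz bound on $B_{2r}$. Hence there is $\eps_0(\theta)>0$ such that $\omega\leq\eps_0$ implies $|u-v|\leq\theta$ on $B_r$. Assume $\omega\leq\eps_0$. For $y\in S(0,\theta)\cap B_r$, using $u\geq0=u(0)$, we get
\[
|y|^2/c\leq v(0)+v(y)-2v(y/2)\leq u(y)+4\theta\leq5\theta .
\]
Since $S(0,\theta)$ is convex, for small $\theta$ it follows that $S(0,\theta)\subset B_{c\sqrt\theta}\subset B_r$. We use the second order Taylor polynomial of $v$ at $0$ as a competitor. By \eqref{third},
\[
E(0,\theta)\leq c\,\theta^{1/2}(E+\omega)+c\,\theta^{-1-n/2}\omega .
\]
Fix $\theta$ so that also $c\theta^{1/2}\leq1/2$. This proves the lemma when $\omega\leq\eps_0$. Otherwise $E(0,\theta)\leq1\leq\omega/\eps_0$.
\end{proof}

From now on $\theta$ is fixed. Given $x$ and $h$ with $S(x,2h)\Subset\Omega$, we set $h_j:=\theta^jh$. The symbols
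\[
S_j,\quad A_j,\quad\cE_j,\quad\cE_j^*,\quad d_j,\quad d_j^*,\quad E_j,\quad\omega_j
\]
denote the objects attached to $(x,h_j)$. We choose a polynomial $P_j$ attaining $E_j$. Summing the inequality of Lemma \ref{decay} gives
\begin{equation}\label{sumE}
\sum_{j=i}^mE_j\leq2E_i+c\sum_{j=i}^{m-1}\omega_j .
\end{equation}

\subsection{The shape of the sections}

\begin{Proposition}\label{shape}
For every $m\geq0$,
\begin{equation}\label{ecc}
|A_0^{-1}A_m|+|A_m^{-1}A_0|\leq c\exp\Big(c\sum_{j<m}\omega_j\Big).
\end{equation}
If $\sum_j\omega_j<\infty$, then $u$ has a second order Taylor expansion at $x$, with $D^2u(x)=\lim_jD^2P_j$ and $|D^2u(x)|\leq c\sup_j|A_j^{-1}|^2$.
\end{Proposition}

\begin{proof}
Put $Q_j:=D^2P_j$. We have $\fint_{S_j}|P_j-\ell_x|\leq2h_j$ and $\fint_{S_{j+1}}|P_{j+1}-P_j|\leq ch_j(E_j+E_{j+1})$. All norms on polynomials of degree at most two are equivalent. So, by rescaling and (S2),
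\begin{equation}\label{Q}
|A_j^TQ_jA_j|\leq c,\qquad|A_j^T(Q_{j+1}-Q_j)A_j|\leq c(E_j+E_{j+1}).
\end{equation}

There is a universal $\eps_1>0$ such that $E_j\leq\eps_1$ implies $A_j^TQ_jA_j\geq\eps_1I$. If not, a sequence of rescaled solutions would converge locally uniformly in $B_{1/c_0}$ to a convex polynomial of degree at most two with singular Hessian. This is impossible, because the Monge--Amp\`ere measure of the limit is at least $\lambda\,dy$.

Define $H_j:=Q_j$ if $E_j\leq\eps_1$, and $H_j:=(A_jA_j^T)^{-1}$ otherwise. In both cases
\begin{equation}\label{H}
H_j\xi\cdot\xi\approx|A_j^{-1}\xi|^2\qquad\text{for all }\xi\in\R^n .
\end{equation}
With $\delta_j:=c(E_j+E_{j+1})$, we have
\[
(1+\delta_j)^{-1}H_j\leq H_{j+1}\leq(1+\delta_j)H_j .
\]
When $E_j,E_{j+1}\leq\eps_1$, this follows from \eqref{Q}, \eqref{H} and (S2). In the other cases $E_j+E_{j+1}>\eps_1$, and it follows from \eqref{H} and (S2) alone. Multiplying these inequalities and using \eqref{sumE} and \eqref{H}, we obtain \eqref{ecc}.

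Suppose now that $\sum\omega_j<\infty$. Then $\sum E_j<\infty$. Hence $H_j=Q_j$ for large $j$, and $H_j$ converges to a matrix $H$ with $|H|\leq c\sup_j|A_j^{-1}|^2<\infty$. On a fixed ball $B_r$ the convex functions
\[
v_j(y):=h_j^{-1}(u-\ell_x)(x+\sqrt{h_j}\,y)
\]
satisfy $0=v_j(0)\leq v_j\leq1$. Since $E_j\to0$, each of their locally uniform subsequential limits is $\frac12Hy\cdot y$ plus an affine function. The limit is nonnegative and vanishes at $0$, so the affine function is zero. Thus $v_j\to\frac12Hy\cdot y$ uniformly on $B_{r/2}$. As $h_{j+1}/h_j$ is constant, this is the Taylor expansion.
\end{proof}

\section{Proof of Theorems \ref{T2}--\ref{T3}: Hessian bounds}

\subsection{The linearised operator}
In this subsection $u$ is smooth and $S(x,2h)\Subset\Omega$. Put $U:=\cof D^2u$ and
\[
\cL\varphi:=U^{ij}\varphi_{ij}=\partial_i(U^{ij}\varphi_j).
\]
Then $\det U=f^{n-1}$ and $\cL(u-\ell_y)=nf$ for every $y$.

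\begin{Lemma}\label{locmax}
Let $\varphi$ be continuous on $\overline{S(x,h)}$ and of class $C^2$ inside, with $\cL\varphi\geq0$. Then $\sup_{S(x,h/2)}\varphi\leq c\fint_{S(x,h)}\varphi_+$.
\end{Lemma}

\begin{proof}
Rescale so that $h=1$. Put $b:=1-(u-\ell_x)$ and $k:=np/2$. We may assume that $b^k\varphi$ has a positive maximum, at a point $y\in S(x,1)$. By (S3), for $\tau=b(y)^p/c$ we have $b\geq b(y)/2$ on $S(y,2\tau)$. Hence $\varphi\leq2^k\varphi(y)$ there. The function
\[
\psi:=\varphi-\tfrac12\varphi(y)-2^k\varphi(y)(u-\ell_y)/\tau
\]
is nonpositive on $\partial S(y,\tau)$. It satisfies $\psi(y)=\varphi(y)/2$ and $\cL\psi\geq-c\varphi(y)/\tau$. Apply the Alexandrov--Bakelman--Pucci estimate \cite[Theorem 9.1]{GT} on the set $S(y,\tau)\cap\{\psi>0\}$, after rescaling $S(y,\tau)$. It shows that this set has measure at least $\tau^{n/2}/c$. On it $\varphi>\varphi(y)/2$. So $\int_{S(x,1)}\varphi_+\geq b(y)^k\varphi(y)/c$, and the lemma follows.
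\end{proof}

\begin{Lemma}\label{green}
Let $m\geq0$, and let $\sigma$ be measurable with $0\leq\sigma\leq|S_m|^{-1}\mathbf1_{S_m}$. The solution $G\in W^{1,2}_0(S_0)$ of $-\cL G=\sigma$ can be written as $G=\sum_{j=0}^mZ_j$, where $Z_j\in W^{1,2}_0(S_j)$ and
\[
0\leq Z_j\leq ch_j^{1-n/2},\qquad\int UDZ_j\cdot DZ_j\leq ch_j^{1-n/2}.
\]
\end{Lemma}

\begin{proof}
For $j\leq m$ let $G_j\in W^{1,2}_0(S_j)$ solve $-\cL G_j=\sigma$ in $S_j$, and extend it by zero. Put $G_{m+1}:=0$ and $Z_j:=G_j-G_{j+1}$. The maximum principle gives $0\leq Z_j\leq G_j$. The function $b_j:=h_j-(u-\ell_x)$ vanishes on $\partial S_j$ and solves $-\cL b_j=nf$.

If $j\geq m-1$, then $\sigma\leq ch_j^{-n/2}$. By comparison, $G_j\leq ch_j^{-n/2}b_j\leq ch_j^{1-n/2}$.

Let $j\leq m-2$. Then $\int nfG_j=\int\sigma b_j\leq h_j$. By (S3), for $y\in\partial S_{j+1}$ the section $S(y,h_j/c)$ lies in $S_j\setminus S_{j+2}$, where $\cL G_j=0$. Lemma \ref{locmax} gives $G_j(y)\leq ch_j^{1-n/2}$. Now $\cL Z_j=0$ in $S_{j+1}$ and in $S_j\setminus\overline{S_{j+1}}$, while $Z_j=G_j$ on $\partial S_{j+1}$ and $Z_j=0$ on $\partial S_j$. So $Z_j$ satisfies the same bound everywhere.

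Finally, testing the equations with $G_{j+1}$ gives $\int UDZ_j\cdot DG_{j+1}=0$. Hence $\int UDZ_j\cdot DZ_j=\int\sigma Z_j\leq\sup Z_j$.
\end{proof}

\subsection{A potential estimate along sections}

\begin{Proposition}\label{potential}
Let $u$ be a strictly convex solution of \eqref{MA}, let $S(x,2h)\Subset\Omega$, and let $e$ be a unit vector. If $f_e\in L^2$ in a neighbourhood of $\overline{S(x,2h)}$, then for all $m\geq0$
\begin{equation}\label{pot}
|A_m^{-1}e|\leq c|A_0^{-1}e|+c\sum_{j=0}^m\mu_j,\qquad\mu_j:=h_j^{1/2}\Big(\fint_{S_j}f_e^2\Big)^{1/2}.
\end{equation}
\end{Proposition}

\begin{proof}
We may assume $m\geq1$. In the first three steps $u$ is smooth, and $w:=u_{ee}$.

\emph{Step 1: Averages of $\sqrt w$.} We claim that
\begin{equation}\label{average}
\fint_{S_j}\sqrt w\approx|A_j^{-1}e| .
\end{equation}
Let $\tilde u$ be the solution rescaled at height $h_j$, and $\tilde S$ the rescaled section. By (S1) and the divergence theorem, $\fint_{\tilde S}\Delta\tilde u\leq c$. So $D^2\tilde u\leq cI$ on at least half of $\tilde S$. On that set $D^2\tilde u\geq I/c$ as well, because the determinant is at least $\lambda$. Since $w=D^2\tilde u\,A_j^{-1}e\cdot A_j^{-1}e$, both inequalities in \eqref{average} follow.

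\emph{Step 2: A differential inequality.} Let $(u^{ij}):=(D^2u)^{-1}$. Differentiating $\log\det D^2u=\log f$ twice gives
\[
\cL w=f\,u^{ik}u^{jl}u_{ije}u_{kle}+f_{ee}-f_e^2/f .
\]
In the metric $D^2u$, the vector $e$ has squared length $w$. The Cauchy--Schwarz inequality in this metric yields, for any function $Z$,
\begin{equation}\label{CS}
\Gamma:=UDw\cdot Dw\leq wf\,u^{ik}u^{jl}u_{ije}u_{kle},\qquad Z_e^2\leq\frac wf\,UDZ\cdot DZ .
\end{equation}
Fix $s>\sum_{j\leq m}\mu_j$ and put $\varphi:=(w+s^2)^{1/2}$. By the first inequality in \eqref{CS},
\[
\cL\varphi=\frac{\cL w}{2\varphi}-\frac\Gamma{4\varphi^3}\geq\frac\Gamma{4\varphi^3}+\partial_e\Big(\frac{f_e}{2\varphi}\Big)+\frac{f_ew_e}{4\varphi^3}-\frac{f_e^2}{2f\varphi}.
\]
By the second one, $|f_ew_e|\leq\Gamma+\varphi^2f_e^2/(4f)$. Therefore
\begin{equation}\label{bochner}
\cL\varphi\geq F:=\partial_e\Big(\frac{f_e}{2\varphi}\Big)-\frac{f_e^2}{\lambda s}.
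\end{equation}

\emph{Step 3: Integration.} Let $z$ solve $\cL z=F$ in $S_0$, with $z=0$ on $\partial S_0$. For $\sigma$ as in Lemma \ref{green} we have $\int\sigma z=-\sum_j\int Z_jF$. By \eqref{CS}, $|\partial_eZ_j|/\varphi\leq c(UDZ_j\cdot DZ_j)^{1/2}$. Also $h_j^{1-n/2}\int_{S_j}f_e^2\approx\mu_j^2$. Integrating by parts and using Lemma \ref{green}, we find
\[
\Big|\int\sigma z\Big|\leq\sum_{j=0}^m\int_{S_j}\Big(\frac{|\partial_eZ_j||f_e|}{2\varphi}+\frac{Z_jf_e^2}{\lambda s}\Big)\leq c\sum_{j=0}^m\Big(\mu_j+\frac{\mu_j^2}s\Big)\leq cs .
\]
The choices $\sigma=|S_m|^{-1}\mathbf1_{S_m\cap\{\pm z>0\}}$ give $\fint_{S_m}|z|\leq cs$. Lemma \ref{green} with $m=0$ gives $\fint_{S_0}|z|\leq cs$ in the same way. By \eqref{bochner}, Lemma \ref{locmax} applies to $\varphi-z$. Hence
\[
\fint_{S_m}\sqrt w\leq\sup_{S_m}(\varphi-z)+cs\leq c\fint_{S_0}(\varphi+|z|)+cs\leq c\fint_{S_0}\sqrt w+cs .
\]
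Let $s$ decrease to $\sum_{j\leq m}\mu_j$ and use \eqref{average}. This is \eqref{pot}.

\emph{Step 4: Approximation.} In general, choose $h'>2h$ so that $S':=S(x,h')\Subset\Omega$ and $f_e\in L^2$ near $\overline{S'}$. Let $f_k$ be mollifications of $f$. Let $u_k$ solve $\det D^2u_k=f_k$ in $S'$, with $u_k=u$ on $\partial S'$. By (S5), $u_k$ is smooth and $u_k\to u$ in $C^1_{\rm loc}(S')$. Thus the sections of $u_k$ at $x$ of heights $2h,h_0,\dots,h_m$ converge to those of $u$. For large $k$, the numbers $|A_j^{-1}e|$, $j\leq m$, of $u_k$ and of $u$ are then universally comparable, by (S1). Since $\partial_ef_k\to f_e$ in $L^2(S')$, the numbers $\mu_j$ converge. So \eqref{pot} passes to the limit.
\end{proof}

In the rest of this section $u$ is normalised and $x\in B_{1/2}$. We take a small universal $h$ such that $S(x,2h)\Subset B_{1/8}(x)$, which is possible by (S4). By \eqref{norms}, $|A_0|+|A_0^{-1}|\leq c$.

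\subsection{Theorem \ref{T2} for $n\geq3$}
Since $2<n$, Lemma \ref{lorentz} applies with $q=2$ and $F_j=S_j$. Together with \eqref{pot} it gives
\[
|A_j^{-1}e|\leq N:=c\big(1+\|f_e\|_{L(n,1)(B_1)}\big)\qquad\text{for all }j .
\]
If $0<c_0N|t|<\sqrt h$, choose $j$ with $\sqrt{h_{j+1}}\leq c_0N|t|<\sqrt{h_j}$. Then $x\pm te\in S_j$ by (S1). Hence
\[
0\leq u(x+te)+u(x-te)-2u(x)\leq2h_j\leq cN^2t^2 .
\]
This holds for all $x\in B_{1/2}$, and \eqref{pog} follows.

\subsection{Theorem \ref{T2} for $n=2$}
Rotate so that $e=e_1$, and put $N:=\|f_{x_1}\|_{L(2,1)(B_{3/4})}$. By mollification of $f$ and (S5), it suffices to prove $u_{11}(x)\leq c(1+N)^2$ for smooth $u$.

The map $\Psi(x'):=(u_1(x'),x_2')$ is a diffeomorphism of $B:=B_{1/8}(x)$ onto its image, with Jacobian $u_{11}$. For $x'\in\partial B$ we have
\[
h\leq(Du(x')-Du(x))\cdot(x'-x)\leq c|\Psi(x')-\Psi(x)|,
\]
because $|Du|\leq c$. So, as in \cite{Li}, $\Psi(B)$ contains a disc $\mathcal D$ of universal radius centred at $\Psi(x)$.

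We use $y=\Psi(x')$ as coordinates, and put $v:=1/u_{11}$. Subscripts on $u$ still refer to the original variables. The chain rule gives
\[
\partial_{y_1}x_1'=v,\qquad\partial_{y_1}u_2=-\partial_{y_2}x_1',\qquad\partial_{y_2}u_2=fv,\qquad\partial_{y_1}f=f_{x_1}v .
\]
It follows that $\partial_{y_1}^2(fv)+\partial_{y_2}^2v=0$. This can be written as
\begin{equation}\label{plane}
\mathcal Av=-\partial_{y_1}(f_{x_1}v^2),\qquad\mathcal A:=\partial_{y_1}(f\,\partial_{y_1})+\partial_{y_2}^2 ,
\end{equation}
and $\mathcal A$ is uniformly elliptic with universal constants.

Let $0<\tau<1/2$ and $g:=f_{x_1}v^2\mathbf1_{\{v<\tau\}}$. Split $\{v<\tau\}$ into the sets $\{2^{-k-1}\tau\leq v<2^{-k}\tau\}$. Since $dy=dx'/v$,
\[
\|g\|_{L(2,1)(\mathcal D)}\leq\sum_{k\geq0}(2^{-k}\tau)^2(2^{k+1}/\tau)^{1/2}N\leq c\tau^{3/2}N .
\]
Let $z\in W^{1,2}_0(\mathcal D)$ solve $\mathcal Az=-\partial_{y_1}g$. By Meyers' theorem \cite{Me}, the map $g\mapsto Dz$ is bounded on $L^q(\mathcal D)$ for $q$ in a universal neighbourhood of $2$. By real interpolation it is bounded on $L(2,1)$. Stein's embedding then shows that $z$ is continuous, with $\|z\|_\infty\leq c\tau^{3/2}N$.

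Consider $\psi:=(\tau-v+z-\|z\|_\infty)_+$. It satisfies $0\leq\psi\leq\tau\mathbf1_{\{v<\tau\}}$. By \eqref{plane}, $\mathcal A\psi=0$ in the open set $\{\psi>0\}$. So $\psi$ is a subsolution in $\mathcal D$, and the De Giorgi--Moser local bound gives
\[
\psi(\Psi(x))\leq c\tau\,|\mathcal D\cap\{v<\tau\}|\leq c\tau\int_{B\cap\{u_{11}>1/\tau\}}u_{11}\leq\frac{c\tau}{\log(1/\tau)} .
\]
The last step uses the estimate $\int_B|D^2u|\log(2+|D^2u|)\leq c$ of De Philippis and Figalli \cite{DF}. Consequently
\[
\frac1{u_{11}(x)}\geq\tau-c\tau^{3/2}N-\frac{c\tau}{\log(1/\tau)} .
\]
Take $\tau=\eps(1+N)^{-2}$ with $\eps$ small and universal. The right-hand side is then at least $\tau/2$. This completes the proof of Theorem \ref{T2}.

\subsection{The pointwise estimate of Theorem \ref{T3}}\label{pointwise}
Put
\[
\eps_j:=d_j\Big(\fint_{B_{2d_j}(x)}|Df|^{n-1}\Big)^{1/(n-1)}\leq c\int_{2d_j}^{4d_j}\Big(\fint_{B_\rho(x)}|Df|^{n-1}\Big)^{1/(n-1)}d\rho .
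\]
By \eqref{diam} we can take the universal height $h$ so small that $4d_j\leq\theta^{\beta j}/4$ for all $j$. Again by \eqref{diam}, each $\rho$ belongs to at most $c$ of the intervals $[2d_j,4d_j]$. Thus
\begin{equation}\label{sumeps}
\sum_{j\geq i}\eps_j\leq c\,\W_{n-1}(x,\theta^{\beta i}/4).
\end{equation}
Write $W:=\W_{n-1}(x,1/4)$. We claim that, for all $j$,
\begin{equation}\label{claim}
|A_j^{-1}|\leq ce^{cW},\qquad\omega_j\leq ce^{cW}\eps_j .
\end{equation}

Let $n\geq3$. The smallest semi-axis of $\cE_j$ is $l_j=c_0\sqrt{h_j}/|A_j^{-1}|$, and $|S_j|\geq l_j^{n-1}d_j/c$. Since $n-1\geq2$, for every unit vector $e$ H\"older's inequality gives
\[
\mu_j\leq\frac{c\sqrt{h_j}}{l_j}\Big(\frac1{d_j}\int_{B_{d_j}(x)}|Df|^{n-1}\Big)^{1/(n-1)}\leq c|A_j^{-1}|\,\eps_j .
\]
Take the supremum over $e$ in \eqref{pot}. Using also (S2), we obtain
\[
|A_{m+1}^{-1}|\leq c|A_m^{-1}|\leq c+c\sum_{j\leq m}\eps_j|A_j^{-1}| .
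\]
The discrete Gronwall lemma and \eqref{sumeps} give the first inequality in \eqref{claim}. By \eqref{norms} it follows that $|B_{2d_j}|/|S_j|\leq ce^{cW}$. The second inequality then follows from Poincar\'e's inequality on $B_{2d_j}(x)$.

Let $n=2$. Take coordinates $(y_1,y_2)$ centred at $x$, with the long axis of $\cE_j$ in the $y_1$ direction. Let $Q:=(-d_j,d_j)^2$. The vertical chords of $\cE_j$ have length at most $c|\cE_j|/d_j$. The fundamental theorem of calculus on vertical lines and Poincar\'e's inequality on $Q$ give
\begin{align*}
\omega_j\leq c\fint_{\cE_j}|f-(f)_Q|&\leq\frac c{d_j}\int_{-d_j}^{d_j}\operatorname*{ess\,sup}_{|y_2|<d_j}|f-(f)_Q|\,dy_1\\
&\leq\frac c{d_j}\int_Q\Big(\frac{|f-(f)_Q|}{d_j}+|Df|\Big)\leq c\,\eps_j .
\end{align*}
In this case the first inequality in \eqref{claim} follows from \eqref{ecc} and \eqref{sumeps}.

By \eqref{sumeps} and \eqref{claim}, $\sum_j\omega_j<\infty$. Proposition \ref{shape} now gives the Taylor expansion and \eqref{wolff}.

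\section{Proof of Theorems \ref{T1}, \ref{T3} and \ref{T4}: Hessian continuity}

\subsection{A continuity criterion}

\begin{Lemma}\label{criterion}
Let $u$ be a strictly convex solution of \eqref{MA}. Let $O\subset\Omega$ be open, and let $h>0$ be such that $S(x,2h)\Subset\Omega$ for all $x\in O$. If $\sum_j\omega(x,\theta^jh)$ converges uniformly for $x\in O$, then $u\in C^2(O)$.
\end{Lemma}

\begin{proof}
In this proof $C$ may depend on $u$, $\Omega$ and $h$, but not on $x$ or on the indices. Since $\omega_j\leq\Lambda$, the sum of the series is bounded on $O$. So \eqref{norms} and \eqref{ecc} give $|A_j|+|A_j^{-1}|\leq C$.

By Lemma \ref{decay}, $E_m\leq2^{i-m}+c\sum_{j\geq i}\omega_j$ for $i\leq m$. Hence $E_m\to0$ uniformly on $O$. By \eqref{sumE}, the same holds for $\sum_{j\geq m}E_j$. Proposition \ref{shape} and \eqref{Q} give
\[
|D^2u(x)-D^2P_m|\leq C\sum_{j\geq m}E_j .
\]
Choose $r_m=\sqrt{h_m}/C$ such that $B_{r_m}(x)\Subset S_m$ for every $x\in O$. Let $u_m$ be the standard mollification of $u$ at scale $r_m$. Mollification does not change the Hessian of $P_m$, so
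\[
|D^2u_m(x)-D^2P_m|\leq Cr_m^{-n-2}\int_{S_m}|u-P_m|\leq CE_m .
\]
Thus the continuous functions $D^2u_m$ converge uniformly on $O$, and $u\in C^2(O)$.
\end{proof}

Suppose that $\W_{n-1}(\cdot,r)\to0$ uniformly in $B_{1/2}$. Then $\W_{n-1}(\cdot,1/4)$ is bounded there, because $Df\in L^{n-1}(B_1)$. By \eqref{sumeps} and \eqref{claim}, Lemma \ref{criterion} applies with $O=B_{1/2}$. This completes the proof of Theorem \ref{T3}.

\subsection{Absorbing the eccentricity}
We prove Theorems \ref{T1} and \ref{T4} together. In the setting of Theorem \ref{T4}, Caffarelli's theorem \cite{C4} says that the optimal map is a homeomorphism $Du:X\to Y$, where $u$ is a strictly convex Alexandrov solution of \eqref{MA} in $\Omega=X$ with
\[
f=g_0/g_1(Du).
\]
For Theorem \ref{T1} we take $g_0=f$, $g_1=1$ and $Y=\R^n$. Constants may now depend on the upper and lower bounds of $g_0,g_1$.

Fix an open set $O\Subset\Omega$. Take compact neighbourhoods $K_0\subset\Omega$ of $\overline O$ and $K_1\subset Y$ of $Du(\overline O)$. Let $\varpi$ be the sum of the moduli \eqref{DMO} of $g_0$ on $K_0$ and of $g_1$ on $K_1$. Put
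\[
\eta(r):=\int_0^r\varpi(s)\,\frac{ds}s,
\]
so that $\eta(r)\to0$ as $r\to0$. By (S4), \eqref{norms} and \eqref{diam}, there is $C_0$ such that for all small $h$, all $x\in O$ and all $j$,
\begin{equation}\label{small}
S(x,2h)\Subset\Omega,\qquad6(d_j+d_j^*)\leq C_0h_j^\beta .
\end{equation}
In particular, for small $h$, Lemma \ref{ellipsoid} applies to $g_0$ on $\cE_j$ and to $g_1$ on $\cE_j^*$.

The injective map $Du$ sends $f\,dx$ to Lebesgue measure on its image. So, by (S1), for every $a\in\R$,
\[
\int_{S_j}|g_1(Du)-a|\leq\lambda^{-1}\int_{\cE_j^*}|g_1-a| .
\]
Since $|S_j|\approx|\cE_j|=|\cE_j^*|$, it follows that $\omega_j\leq c\mosc(g_0,\cE_j)+c\mosc(g_1,\cE_j^*)$. Let $l_j,l_j^*$ be the smallest semi-axes of $\cE_j,\cE_j^*$. Lemma \ref{ellipsoid} gives
\begin{equation}\label{twoints}
\omega_j\leq c\int_{l_j}^{6d_j}\varpi(r)\,\frac{dr}r+c\int_{l_j^*}^{6d_j^*}\varpi(r)\,\frac{dr}r .
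\end{equation}

Define $\kappa_m:=\max_{j\leq m}\log(|A_j||A_j^{-1}|)$. For $j\leq m$, all semi-axes of $\cE_j$ and $\cE_j^*$ lie between $c_0\sqrt{h_j}\,e^{-\kappa_m}$ and $c_0\sqrt{h_j}\,e^{\kappa_m}$, by \eqref{norms}. Hence each $r$ belongs to at most $c(1+\kappa_m)$ of the intervals in \eqref{twoints} with $j\leq m$. Together with \eqref{small}, this yields
\begin{equation}\label{overlap}
\sum_{j=i}^m\omega_j\leq c(1+\kappa_m)\,\eta(C_0h_i^\beta).
\end{equation}
Inserting \eqref{overlap} with $i=0$ in \eqref{ecc}, we get
\[
\kappa_m\leq\kappa_0+c+c\sum_{j<m}\omega_j\leq\kappa_0+c+c(1+\kappa_m)\,\eta(C_0h^\beta).
\]
The constant $c$ does not depend on $h$. We fix $h$ so small that $c\,\eta(C_0h^\beta)\leq1/2$. Then $\kappa_m\leq2\kappa_0+c$ for all $m$. For this $h$, $\kappa_0$ is bounded on $O$ by \eqref{norms}. Letting $m\to\infty$ in \eqref{overlap}, we see that $\sum_j\omega_j$ converges uniformly on $O$. By Lemma \ref{criterion}, $u\in C^2(O)$.

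This proves Theorem \ref{T1}. In Theorem \ref{T4}, the homeomorphism $Du$ is now of class $C^1$, with Jacobian at least $\lambda$. It is therefore a $C^1$ diffeomorphism.

\section{Proof of Theorem \ref{T5}: optimality}

\subsection{A family of solutions}
Let $J:=\operatorname{diag}(1,\dots,1,1-n)$. Let $b:[0,\infty)\to[0,\infty)$ be smooth and nondecreasing, with $b(0)=0$, and with $|b'|+|b''|+|b'''|$ bounded by a small dimensional constant. For $x\in\overline{B_1}\setminus\{0\}$ the function $t\mapsto|e^{tI+b(t)J}x|$ increases strictly to infinity. Let $t=t(x)\geq0$ be the value at which it equals $1$, and put
\[
\xi:=e^{tI+b(t)J}x,\qquad u(x):=\tfrac12(e^{-2t}-1),\qquad u(0):=-\tfrac12 .
\]
Write $M:=I+b'(t)J$ and $m:=M\xi\cdot\xi$. Implicit differentiation gives $Dt=-e^{tI+bJ}\xi/m$ and
\[
e^{-bJ}D^2u\,e^{-bJ}=\frac Im-\frac{2(M\xi\otimes\xi+\xi\otimes M\xi)}{m^2}+\frac{2m+2|M\xi|^2+b''J\xi\cdot\xi}{m^3}\,\xi\otimes\xi .
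\]
The right-hand side equals $I$ when $b'=b''=0$, so it is close to $I$. Since $\tr J=0$, taking determinants gives
\[
f:=\det D^2u=m^{-n-2}\big(2m+m^2-2|M\xi|^2+b''J\xi\cdot\xi\big)=F\big(\xi_n^2,b'(t),b''(t)\big).
\]
Here $F$ is smooth and $F(\cdot,0,0)=1$. Thus $1/2\leq f\leq2$.

The function $u$ is continuous and has positive Hessian away from $0$, so it is convex. As $|x|\geq e^{-t-b(t)}$, it is differentiable at $0$, with $Du(0)=0$. Hence its Monge--Amp\`ere measure has no atom at $0$, and $u$ is a normalised solution in $B_1$.

For integers $k\geq0$ put
\[
\Sigma_k:=\{k\leq t<k+1\},\qquad l_k:=e^{-k-b(k)},\qquad d_k:=e^{-k+(n-1)b(k)} .
\]
The set $\{t\geq k\}\cup\{0\}$ is an ellipsoid of measure $|B_1|e^{-nk}$, with $n-1$ semi-axes $l_k$ and one semi-axis $d_k$. The shell $\Sigma_k$ does not meet $B_{l_k/c}$. On $\Sigma_k$ we have $|Dt|\leq c/l_k$ and $|\xi_n|\leq c|x_n|/d_k$. Therefore
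\begin{equation}\label{Df}
|Df|\leq c(|b'|+|b''|)\Big(\frac1{d_k}+\frac{\xi_n^2}{l_k}\Big)+\frac{c(|b''|+|b'''|)}{l_k}\qquad\text{on }\Sigma_k .
\end{equation}

\subsection{Proof of (a)}
Take $b(t)=\delta\log\log(t+e)$ with $\delta$ small. Then $f(x)\to1$ as $x\to0$. By \eqref{Df}, $|Df|\leq ce^k(\log(k+e))^\delta/(1+k)$ on $\Sigma_k$. Hence, for small $s$,
\[
s^{1/n}|Df|^*(s)\leq c\,\frac{(\log\log(1/s))^\delta}{\log(1/s)} .
\]
So $Df\in L(n,\gamma)$ for every $\gamma>1$. Since $f$ is bounded, this is also its distributional gradient. On the $x_1$ axis, $(u(x)-u(0))/x_1^2=e^{2b(t)}/2\to\infty$ as $x\to0$. Thus $u$ is not $C^{1,1}$ near $0$.

\subsection{Proof of (b)}
Take $b(t)=\delta t$ for $t\leq T-1$ and $b(t)=\delta T$ for $t\geq T+1$. Join the two pieces by a translate of a fixed smooth nondecreasing profile multiplied by $\delta$, and choose $\delta=\delta(n)$ small. Near the origin $u=\frac12(|e^{\delta TJ}x|^2-1)$. So $u$ is smooth and $u_{11}(0)=e^{2\delta T}$. Also $Df=0$ on $\Sigma_k$ for $k\geq T+1$. By \eqref{Df},
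\[
\|Df\|_{L(n,1)}\leq c\sum_{k<T+1}\frac{e^{-k}}{l_k}=c\sum_{k<T+1}e^{b(k)}\leq ce^{\delta T}.
\]

By Minkowski's inequality, $\W_q(0,1/4)\leq\sum_{k<T+1}I_k$, where $I_k$ is the same potential computed with $|Df|\mathbf1_{\Sigma_k}$ in place of $|Df|$. We have
\[
\frac{|\Sigma_k\cap B_\rho|}{|B_\rho|}\leq c\Big(\frac{l_k}\rho\Big)^{n-1}\min\Big\{1,\frac{d_k}\rho\Big\}.
\]
If $k\leq T-2$, then $b''=b'''=0$ on $\Sigma_k$, and \eqref{Df} gives
\begin{equation}\label{Ik}
I_k\leq c\int_{l_k/c}^\infty\Big(\frac1{d_k}+\frac{\min\{1,\rho/d_k\}^2}{l_k}\Big)\Big(\frac{l_k}\rho\Big)^{\frac{n-1}q}\min\Big\{1,\frac{d_k}\rho\Big\}^{\frac1q}d\rho .
\end{equation}
For the at most three remaining values of $k$, the same bound holds with $1/l_k$ in place of the first factor.

Let $q=n-1$. Then \eqref{Ik} gives $I_k\leq c$ for $k\leq T-2$. The remaining terms are at most $c(1+\log(d_k/l_k))\leq cT$. Hence $\W_{n-1}(0,1/4)\leq cT$.

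Let $1\leq q<n-1$. Choose $0<\sigma\leq1$ with $1+\sigma<(n-1)/q$, and use $\min\{1,\rho/d_k\}^2\leq(\rho/d_k)^\sigma$ in \eqref{Ik}. For $k\leq T-2$ we get
\[
I_k\leq c(n,q)(l_k/d_k)^\sigma=c(n,q)e^{-n\sigma\delta k}.
\]
The remaining terms are at most $c(n,q)$. Hence $\W_q(0,1/4)\leq c(n,q)$, and Theorem \ref{T5} is proved.

\end{document}
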